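\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,total={6.5in,9in}]{geometry}

\newcommand{\cA}{\mathcal A}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\Ex}{\mathbb E}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\title[Almost quadratically many angles]{Point sets far from a line or circle determine almost quadratically many angles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that if every line and every circle omits at least $k$ points of a finite set $P\subset\R^2$, then some point of $P$ is the centre of at least $k^2\exp(-C\sqrt{\log k})$ distinct angles. In particular, $n$ points in general position determine $n^{2-o(1)}$ pinned angles, and this exponent is optimal. The previous bound, due to Bhowmick, Roche-Newton and Warren, was $n^{1+c}$ for a small constant $c>0$. We also show that their classification of the sets with few pinned angles holds for every $c<3/10$.
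\end{abstract}

\maketitle

\section{Introduction}

We study how few distinct angles a planar point set can determine. For a finite set $P\subset\R^2$ and a point $q$, called the \emph{pin}, let $\cA_q(P)\subseteq[0,\pi]$ be the set of angles $\angle pqr$, where $p$ and $r$ are distinct points of $P\setminus\{q\}$. If $|P|=n$ then $|\cA_q(P)|<n^2$. At the other extreme, the regular $n$-gon has only $n-2$ angles.

Call $P$ \emph{exceptional} if one of the following holds:
\begin{itemize}
\item all but at most one of its points are collinear;
\item all but two of its points lie on a line, and these two are mirror images in that line;
\item it is contained in the union of a circle and its centre.
\end{itemize}
Bhowmick, Roche-Newton and Warren \cite{BRW} proved that every large non-exceptional set has a pin $q\in P$ with $|\cA_q(P)|\ge n^{1+c}$. Their constant $c>0$ comes from the weak polynomial Freiman--Ruzsa theorem and the subspace theorem. It is very small even when $P$ is in \emph{general position}, meaning that no three points are collinear and no four are cocircular.

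Our main result gives the optimal exponent whenever a positive proportion of $P$ lies off each line and circle.\footnote{The notation $U\ll V$, $V\gg U$ and $U=O(V)$ means that $U\le CV$ for an absolute constant $C$. The letter $C$ may denote different absolute constants in different places.}

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $k\ge1$, and let $P\subset\R^2$ be a finite set such that every line and every circle omits at least $k$ points of $P$. Then some $q\in P$ satisfies
\[
|\cA_q(P)|\ge k^2\exp\big(-C\sqrt{\log k}\big).
\]
\end{theorem}

Applying this to the set of pins with few angles gives the following structural statement.

\begin{corollary}\label{cor:pins}
Let $P\subset\R^2$ be finite and let $N\ge2$. Among the points $q\in P$ with $|\cA_q(P)|\le N$, all but at most $N^{1/2}\exp(C\sqrt{\log N})$ lie on a single line or circle.
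\end{corollary}

Ascoli et al.\ \cite{Asc} conjectured that $n$ points in general position determine $\gg n^2$ angles in total, which would match a construction of Fleischmann et al.\ \cite{Fle}. Theorem~\ref{thm:main} proves this up to a factor $\exp(O(\sqrt{\log n}))$, with a single pin. By Corollary~\ref{cor:pins}, for each fixed $\epsilon>0$ all but $o(n)$ of the pins then give $n^{2-\epsilon}$ angles. Before \cite{BRW}, superlinear bounds were known for special sets, such as non-cocircular sets in convex position, where Konyagin, Passant and Rudnev \cite{KPR} obtained the exponent $5/4$.

Some loss in Theorem~\ref{thm:main} is unavoidable. The angles of the $\sqrt n\times\sqrt n$ grid are arguments of products of two Gaussian integers of norm at most $2n$, and Erd\H{o}s's multiplication table argument shows that there are only $o(n^2)$ such products.

With no hypothesis beyond that of \cite{BRW}, we obtain an explicit exponent.

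\begin{theorem}\label{thm:all}
If $n$ is large and $P\subset\R^2$ is a non-exceptional set of $n$ points, then some $q\in P$ satisfies $|\cA_q(P)|\ge n^{13/10}(\log n)^{-C}$.
\end{theorem}

We do not know whether $13/10$ can be replaced by $2-o(1)$ here. Theorem~\ref{thm:main} leaves only the sets with all but $n^{1-\epsilon}$ of their points on one line or circle; see Section~\ref{sec:rich}.

\subsection{A sketch of the proof of Theorem~\ref{thm:main}}

As in \cite{BRW}, we encode the direction from $q$ to $a$ by the complex number $\delta(q,a)=(a-q)/(\bar a-\bar q)$. Few angles at $q$ means many multiplicative relations among these numbers. We work with two sets $X$ and $Y$, each having many relations when seen from the other. We show that any such pair yields a much smaller pair with almost the same property, which cannot go on forever.

We may assume that the points lie in a number field. At each place $v$ we group them into cells according to $v$-adic closeness. Suppose that $|\delta(q,a)|_v$ is tiny for all $q$ and $a$ in certain small subsets. A relation cannot have just one factor of unusual size, so the relations pass to these subsets, and we have our smaller pair. If such subsets are rare, we apply the product formula to determinants $\det(1/\delta(q_i,a_j))$. This shows that a typical fibre of a relation is distributed like $X$ at most places. It follows that the angles have small height, which contradicts a theorem on small points of subvarieties of tori.

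The overall strategy comes from OpenAI's proof of the weak pinned distance theorem \cite{OAI}. That paper introduces the transfer to a number field, the cells and random grids at each place, and the dichotomy between concentration in small cells and equidistribution of fibres. It gives no rate of decay, and we use none of its results.

Angles raise three further difficulties. A relation involves four points besides the pin; we handle this with $\Lambda(4)$ constants, in the spirit of Bourgain and Chang \cite{BC}. The numerator and denominator of $\delta$ can cancel; for this reason we replace the variance identity of \cite{OAI} by a determinant argument, related to that of Bombieri and Pila \cite{BP}. Finally, the smaller pair might lie on a circle; we exclude this by polynomial partitioning.

\section{Measuring the multiplicative structure at a pin}\label{sec:lambda}

We identify $\R^2$ with $\C$. A \emph{generalised circle} is a line or a circle. Note that $\delta(q,a)=\delta(a,q)$.

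Let $Y\subset\C$ be finite and let $q\notin Y$. A \emph{solution} is a quadruple $(a_1,a_2,a_3,a_4)\in Y^4$ with
\begin{equation}\label{eq:sol}
\delta(q,a_1)\delta(q,a_2)=\delta(q,a_3)\delta(q,a_4).
\end{equation}
For $f_1,\dots,f_4:Y\to[0,\infty)$, let $E(f_1,f_2,f_3,f_4)$ be the sum of $\prod_if_i(a_i)$ over all solutions, and put $E(f)=E(f,f,f,f)$. Fourier inversion on the group generated by the numbers $\delta(q,a)$ and H\"older's inequality give
\begin{equation}\label{eq:holder}
E(f_1,f_2,f_3,f_4)\le\prod_iE(f_i)^{1/4}.
\end{equation}
For non-empty $S\subseteq Y$, let $\Lambda_q(S)$ be the maximum of $E(f)$ over $f\ge0$ supported in $S$ with $\|f\|_2=1$. Then $1\le\Lambda_q(S)\le|S|^2$. For $R\ge1$ define
\[
m_q(Y,R)=\max\{|S|:S\subseteq Y,\ \Lambda_q(S)\le R\},\qquad
\rho_q(Y)=\int_1^\infty m_q(Y,R)R^{-5/4}\,dR .
\]
Thus $\rho_q(Y)/|Y|$ is small when every large subset of $Y$ carries many solutions.

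Suppose that $|\cA_q(Y)|\le N$ with $N\ge1$. Each ratio $\delta(q,a)/\delta(q,a')$ is $1$ or $e^{\pm2i\theta}$ with $\theta\in\cA_q(Y)$, so there are at most $3N$ ratios. By Cauchy--Schwarz, $\Lambda_q(S)\ge|S|^2/(3N)$. Hence $m_q(Y,R)\le\min(|Y|,\sqrt{3NR})$, and
\begin{equation}\label{eq:rhoN}
\rho_q(Y)\ll|Y|^{1/2}N^{1/4}.
\end{equation}

A \emph{pair} $(X,Y)$ consists of two disjoint, non-empty, finite subsets of $\C$. It is \emph{non-degenerate} if no generalised circle contains both more than half of $X$ and more than half of $Y$. Put
\[
\beta(X,Y)=\frac1{|X||Y|}\Big(\sum_{q\in X}\rho_q(Y)+\sum_{a\in Y}\rho_a(X)\Big).
\]
Since $\rho_q$ is monotone, passing to subsets of density at least $c$ increases $\beta$ by a factor of at most $c^{-2}$. The range $R\ge|Y|^2$ gives $\rho_q(Y)\ge4|Y|^{1/2}$, so
\begin{equation}\label{eq:size}
|X|,|Y|\ge\beta(X,Y)^{-2}.
\end{equation}
Most of the paper is devoted to the following inductive step.

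\begin{proposition}\label{prop:step}
There is an absolute constant $C_0>1$ such that the following holds for every integer $M\ge C_0$. If $(X,Y)$ is non-degenerate and $\beta(X,Y)\le M^{-10}$, then there is a non-degenerate pair $(X',Y')$ with
\[
|X'||Y'|\le M^{-1/2}|X||Y|\quad\text{and}\quad\beta(X',Y')\le C_0\,\beta(X,Y).
\]
\end{proposition}

\subsection{A decomposition into extremal functions}

Fix $q\notin Y$ and start with $r_0=1_Y$. Given $r_{j-1}\ne0$ with support $S_j$, put $\Lambda_j=\Lambda_q(S_j)$ and let $f_j$ attain this maximum. Let $w_j>0$ be the largest number for which $r_j=r_{j-1}-w_jf_j^2$ is non-negative. The supports shrink strictly, so the process stops, and then
\begin{equation}\label{eq:decomp}
\sum_jw_jf_j^2=1_Y.
\end{equation}
If $j$ is the first index with $\Lambda_j\le R$, then $\sum_{i\ge j}w_i=\sum_ar_{j-1}(a)\le|S_j|\le m_q(Y,R)$. Integrating against $R^{-5/4}$ shows that the measure
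\[
g_q(Z)=\sum_jw_j\Lambda_j^{-1/4}\|f_j1_Z\|_2^2\qquad(Z\subseteq Y)
\]
satisfies $g_q(Y)\le\rho_q(Y)$. Lagrange multipliers give $E(1_{\{a\}},f_j,f_j,f_j)=\Lambda_jf_j(a)$ whenever $f_j(a)>0$. Therefore
\begin{equation}\label{eq:EL}
E(f_j1_S,f_j,f_j,f_j)=\Lambda_j\|f_j1_S\|_2^2\qquad(S\subseteq Y),
\end{equation}
and by symmetry the same holds in each of the four positions.

\begin{lemma}\label{lem:local}
Let $\emptyset\ne Y'\subseteq Z\subseteq Y$. Suppose that every solution with $a_1\in Y'$ has at least one of $a_2,a_3,a_4$ in $Z$. Then $\rho_q(Y')\le72\,g_q(Z)$.
\end{lemma}

\begin{proof}
Let $S\subseteq Y'$ satisfy $\Lambda_q(S)\le R$. By \eqref{eq:EL}, the hypothesis and \eqref{eq:holder},
\[
\Lambda_j\|f_j1_S\|_2^2\le3E(f_j1_S)^{1/4}E(f_j1_Z)^{1/4}\Lambda_j^{1/2}\le3R^{1/4}\Lambda_j^{3/4}\|f_j1_S\|_2\|f_j1_Z\|_2 .
\]
Since also $S\subseteq Z$, we get $\|f_j1_S\|_2^2\le9\min(1,\sqrt{R/\Lambda_j})\|f_j1_Z\|_2^2$. Summing with the weights $w_j$ and using \eqref{eq:decomp},
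\[
m_q(Y',R)\le9\sum_jw_j\min\big(1,\sqrt{R/\Lambda_j}\big)\|f_j1_Z\|_2^2 .
\]
Now use $\int_0^\infty\min(1,\sqrt{R/\Lambda})R^{-5/4}\,dR=8\Lambda^{-1/4}$.
\end{proof}

\begin{lemma}\label{lem:tuples}
Let $M\ge1$ and $(e_1,\dots,e_6)=(1,1,1,-1,1,-1)$. There are a random point $a\in Y$ and random tuples $F^1,\dots,F^6\in Y^M$ such that:
\begin{enumerate}
\item the point $a$ and each entry $F^l_i$ are uniformly distributed on $Y$;
\item $\delta(q,a)^2=\prod_{l}\delta(q,F_i^l)^{e_l}$ for every $1\le i\le M$;
\item the probability that some $F^l$ has a repeated entry is at most $3M^2\rho_q(Y)/|Y|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $j$ with probability $w_j/|Y|$, and then a solution with probability $\Lambda_j^{-1}\prod_if_j(a_i)$. By \eqref{eq:decomp} and \eqref{eq:EL}, each $a_i$ is uniform on $Y$. Put $a=a_1$ and $\delta_i=\delta(q,a_i)$. Equation \eqref{eq:sol} has the three forms
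\[
\delta_1\delta_2=\delta_3\delta_4,\qquad\delta_1/\delta_3=\delta_4/\delta_2,\qquad\delta_3/\delta_2=\delta_1/\delta_4 .
\]
In each form, given $j$ and the common value, the pairs of points on the two sides are independent and identically distributed. Sample $M$ independent copies from each of these three conditional distributions, and let $(F^1,F^2)$, $(F^3,F^4)$ and $(F^5,F^6)$ be their coordinates. Then (1) holds. The three left-hand sides multiply to $\delta_1^2$, which gives (2).

By symmetry, two given entries of one tuple agree with probability $\Pr(a_1=a_3)$. Given $j$, this probability is $\sigma/\Lambda_j$, where $\sigma$ is the sum of $f_j(b)f_j(b')$ over all $b,b'$ with $\delta(q,b)=\delta(q,b')$. The solutions with $\delta_1=\delta_3$ show that $\sigma^2\le\Lambda_j$. Hence $\Pr(a_1=a_3)\le g_q(Y)/|Y|$, and (3) follows from the union bound.
\end{proof}

\section{Some pre-processing via incidence geometry}

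Call a pair $(X,Y)$ \emph{$\tau$-separated} if every generalised circle meeting both sets contains at most $\tau|X|$ points of $X$ and at most $\tau|Y|$ points of $Y$. This forces $|X|,|Y|\ge1/\tau$. Subsets of density at least $c$ form a $(\tau/c)$-separated pair.

\begin{lemma}\label{lem:sep}
Let $0<\tau<1$, and let $(X,Y)$ be non-degenerate with $|X|,|Y|\ge10^4\tau^{-2}$. Then $X$ and $Y$ have subsets of density at least $1/20$ which form a $20\tau$-separated pair.
\end{lemma}

\begin{proof}
Call a generalised circle heavy if it contains more than $\tau|X|$ points of $X$ or more than $\tau|Y|$ points of $Y$. Two generalised circles share at most two points, so by inclusion--exclusion at most $4/\tau$ are heavy. Delete the at most $16\tau^{-2}$ points which lie on two of them.

Suppose that $x_i|X|$ and $y_i|Y|$ points remain on the $i$th heavy one. If every $y_i\le3/4$ then $\sum x_iy_i\le3/4$. If, say, $y_1>3/4$, then $x_1\le1/2$ and $\sum x_iy_i\le x_1+(1-x_1)/4<3/4$. So at least a fifth of the elements $(q,a)$ of the original set $X\times Y$ remain and do not lie on a common heavy generalised circle.

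For each heavy generalised circle, toss a coin and delete either its points in $X$ or its points in $Y$. Each such $(q,a)$ survives with probability at least $1/4$. Thus for some outcome both densities are at least $1/20$, and no heavy generalised circle meets both sets.
\end{proof}

The next lemma is a weighted bound of Szemer\'edi--Trotter type.

\begin{lemma}\label{lem:inc}
Let $Y\subset\R^2$ be finite and let $r\ge1$ be an integer. Let $S_1,\dots,S_m\subseteq Y$ have weights $W_i\ge0$. Suppose that each $S_i$ has at least $20r$ points, and lies on a generalised circle containing at most $|Y|/r$ points of $Y$. If any two distinct points lie together in sets of total weight at most $W$, then $\sum_iW_i|S_i|^2\ll W|Y|^2/r$.
\end{lemma}

\begin{proof}
By the partitioning theorem of Guth and Katz \cite{GK}, there is a non-zero polynomial of degree at most $r$, with zero set $V$, such that each component of $\R^2\setminus V$ contains $O(|Y|/r^2)$ points of $Y$. At most $r$ generalised circles are contained in $V$, and the sets on these contribute at most $2Wr(|Y|/r)^2$.

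Any other $S_i$ has at most $2r$ points on $V$, and its remaining points lie in at most $2r+1$ components. By Cauchy--Schwarz it contains $\gg|S_i|^2/r$ pairs of distinct points in a common component. The set $Y$ has only $O(|Y|^2/r^2)$ such pairs, and the bound follows.
\end{proof}

\section{Controlling the heights of the points}

Call a pair \emph{algebraic} if its points are algebraic numbers. Let $\K\subset\C$ be a number field which contains them and is closed under complex conjugation. For a place $v$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value on $\mathbb Q$. We write $\int\cdot\,dv$ for the sum over places with weights $[\K_v:\mathbb Q_v]/[\K:\mathbb Q]$. The archimedean places have total weight $1$. The rule $|x|_{\bar v}=|\bar x|_v$ defines a weight-preserving involution $v\mapsto\bar v$.

The height $h(x)=\int\log^+|x|_v\,dv$ does not depend on $\K$. For $x\neq0$, the product formula $\int\log|x|_v\,dv=0$ gives
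\[
h(x)=h(1/x)=\tfrac12\int\big|\log|x|_v\big|\,dv .
\]
Also $h(\bar x)=h(x)$, $h(xy)\le h(x)+h(y)$ and $h(x+y)\le h(x)+h(y)+\log2$, and roots of unity have height $0$. See \cite[Chapter 1]{BG} for these facts.

For independent uniform $q,q'\in X$ and $a,a'\in Y$, consider the two random variables
\begin{equation}\label{eq:angleheights}
h\big(\delta(q,a)/\delta(q,a')\big)\quad\text{and}\quad h\big(\delta(q,a)/\delta(q',a)\big).
\end{equation}
Let $G=G(X,Y)\ge0$ be the least number which each of them exceeds with probability at most $10^{-3}$. In this section we show that $G\gg1$, and that almost all the points may be taken to have height $O(G)$.

\subsection{The angles cannot have tiny height}

We use the following special case of a theorem of Bombieri and Zannier \cite{BZ}; see also \cite[Section 4.2]{BG}.

\begin{theorem}\label{thm:BZ}
For each $m$ there are $\epsilon_m>0$ and $N_m$ with the following property. For any non-zero algebraic $c_1,\dots,c_m$, the equation $c_1x_1+\dots+c_mx_m=1$ has at most $N_m$ solutions in algebraic numbers of height at most $\epsilon_m$ for which no non-empty subsum vanishes.
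\end{theorem}

The next proof adapts the three-pin argument of \cite{BRW}.

\begin{lemma}\label{lem:Glow}
There are absolute constants $\eta_0>0$ and $0<\tau_0\le10^{-4}$ such that every $\tau_0$-separated algebraic pair has $G>\eta_0$.
\end{lemma}

\begin{proof}
Take $\eta_0=\frac14\min_{m\le5}\epsilon_m$ and suppose that $G\le\eta_0$. By averaging, we can fix distinct $q_1,q_2,q_3\in X$ and $a'\in Y$ such that, for at least half of the points $a\in Y$, the numbers $s_i=\delta(q_i,a)$ satisfy $h(s_i/\delta(q_i,a'))\le\eta_0$ for $i=1,2,3$. Eliminating $a$ and $\bar a$ from the equations $a-s_i\bar a=q_i-s_i\bar q_i$ gives
\[
(q_2-q_3)s_1+(q_3-q_1)s_2+(q_1-q_2)s_3+(\bar q_1-\bar q_2)s_1s_2+(\bar q_2-\bar q_3)s_2s_3+(\bar q_3-\bar q_1)s_3s_1=0 .
\]
Split these six non-zero terms into minimal vanishing subsums, and fix one of the $O(1)$ possible partitions. Divide each subsum by one of its terms and absorb the constants $\delta(q_i,a')$ into the coefficients. Theorem~\ref{thm:BZ} then shows that the ratio of two monomials in the same subsum takes $O(1)$ values.

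Unless the partition is $\{s_1,s_2s_3\},\{s_2,s_3s_1\},\{s_3,s_1s_2\}$, one such ratio has the form $s_i$ or $s_i/s_j$. For that remaining partition, the product of the first two ratios is $s_3^{-2}$. So in every case some $s_i$ or $s_i/s_j$ takes $O(1)$ values. Fixing $s_i$ puts $a$ on a line through $q_i$, and fixing $s_i/s_j$ puts $a$ on a generalised circle through $q_i$ and $q_j$. Hence $|Y|/2\ll\tau_0|Y|$, which is false for small $\tau_0$.
\end{proof}

\subsection{Redrawing the pair}

A \emph{redrawing} of $(X,Y)$ is a map $x\mapsto x'$ from $X\cup Y$ to $\C$ such that $a'-q'$ is a real multiple of $a-q$ for all $q\in X$ and $a\in Y$. The pair is \emph{flexible} if it has a redrawing other than the maps $x\mapsto\lambda x+\mu$ with $\lambda\in\R$. Pairs on a conic can be flexible (compare \cite{BR}), so the angles need not control the heights of the original points. We impose the following condition.
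\begin{itemize}
\item[$(*)$] Either $(X,Y)$ is flexible, or no subsets of $X$ and $Y$ of density at least $1/2$ form a flexible pair.
\end{itemize}

\begin{lemma}\label{lem:redraw}
Let $(X,Y)$ be a $\tau$-separated algebraic pair satisfying $(*)$, where $\tau\le\tau_0$. Then there is a $\tau$-separated algebraic pair with the same cardinalities and the same values of $\beta$ and $G$, in which at least half of each set has height $O(G)$.
\end{lemma}

\begin{proof}
Choose $q_1,q_2,q\in X$ and $a_1,a_2,a\in Y$ independently at random. With probability at least $1-18\cdot10^{-3}-8\tau\ge0.98$, both of the following hold:
\begin{itemize}
\item $h(\delta(x,y)/\delta(q_1,a_1))\le2G$ for all $x\in\{q_1,q_2,q\}$ and $y\in\{a_1,a_2,a\}$;
\item $q_1\ne q_2$ and $a_1\ne a_2$, the line $q_1q_2$ avoids $a_1,a_2,a$, and the line $a_1a_2$ avoids $q_1,q_2,q$.
\end{itemize}
Fix $q_1,q_2,a_1,a_2$ so that they hold for a proportion at least $0.98$ of the elements $(q,a)\in X\times Y$, and call these elements good. Let $X_0$ consist of $q_1,q_2$ and the first coordinates of good elements, and define $Y_0$ likewise. Translate and rotate so that $q_1=0$ and $\delta(q_1,a_1)=1$, and put $\zeta_0=q_2$.

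For $\zeta\in\C$ set $q_1^\zeta=0$ and $q_2^\zeta=\zeta$. For $a\in Y_0$, let $a^\zeta$ be the intersection of the two lines through $q_i^\zeta$ parallel to $q_ia$. For $q\in X_0$, let $q^\zeta$ be the intersection of the two lines through $a_i^\zeta$ parallel to $a_iq$; this is consistent when $q$ is $q_1$ or $q_2$. A line through $p$ with direction $\delta$ has equation $z-\delta\bar z=p-\delta\bar p$. Since $G\gg1$, solving these equations gives
\[
x^\zeta=\alpha_x\zeta+\alpha_x'\bar\zeta\qquad(x\in X_0\cup Y_0),
\]
where $\alpha_x,\alpha_x'$ are algebraic of height $O(G)$. Note that $x^{\zeta_0}=x$.

\textbf{Case 1: $(X,Y)$ is flexible.} The redrawings fixing $q_1=0$ form a real vector space of dimension at least $2$. One which sends $q_2$ to $\zeta$ equals $x\mapsto x^\zeta$ on $X_0\cup Y_0$. By separation, no line through a point of $X$ contains $Y_0$, and no line through a point of $Y$ contains $X_0$. So the image of each other point is determined as the intersection of two lines. Hence there is exactly one such redrawing for every $\zeta$. It is real-linear in $\zeta$, and it is algebraic when $\zeta$ is.

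The coincidence of two points, and the property that four points lie on a generalised circle, are homogeneous polynomial conditions on $(\operatorname{Re}\zeta,\operatorname{Im}\zeta)$. Those which fail at $\zeta_0$ hold only on finitely many lines through $0$. Let $\zeta$ be a root of unity off these lines. The redrawn pair is $\tau$-separated and has the same numbers $\delta(q,a)$, and the images of $X_0$ and $Y_0$ have height $O(G)$.

\textbf{Case 2: $(X,Y)$ is not flexible.} Put $\zeta_1=i\zeta_0$. The matrix
\[
b(q,a)=\operatorname{Im}\big((a^{\zeta_1}-q^{\zeta_1})(\bar a-\bar q)\big)\qquad(q\in X_0,\ a\in Y_0)
\]
has rank at most $6$. Suppose that it vanishes at every good element. At least half of the points $q\in X$ are good with all but $0.04|Y|$ points of $Y$, and the corresponding rows are spanned by at most six of them. So all these rows vanish on a common set of at least $0.76|Y|$ columns. The rows of $q_1$ and $q_2$ are zero, and we include them too. On the resulting subsets, $x\mapsto x^{\zeta_1}$ is a redrawing which changes the direction of $q_1q_2$. This contradicts $(*)$.

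Thus $b(q,a)\ne0$ for some good $(q,a)$. The equation $a^\zeta-q^\zeta=\delta(q,a)\overline{(a^\zeta-q^\zeta)}$ has the form $u\zeta+u'\bar\zeta=0$, with $u,u'$ of height $O(G)$. It holds at $\zeta_0$ and fails at $\zeta_1$, so $h(\zeta_0/\bar\zeta_0)=O(G)$. Rescale the pair so that $|\zeta_0|=1$. Then $\zeta_0^2=\zeta_0/\bar\zeta_0$, and so $\zeta_0$ and all the points of $X_0\cup Y_0$ have height $O(G)$.
\end{proof}

\subsection{Pins of large height}

\begin{lemma}\label{lem:heavy}
Let $(X,Y)$ be a $\tau_0$-separated algebraic pair, and suppose that at least half of the points of $Y$ have height at most $H$, where $H\ge1$. Then all but $O(\beta(X,Y)|X|)$ points of $X$ have height $O(H)$.
\end{lemma}

\begin{proof}
Let $Y_0$ be the set of points of $Y$ of height at most $H$. It suffices to show that $\rho_q(Y_0)\gg|Y|$ whenever $q\in X$ and $h(q)>CH$, with $C$ large. For each solution in $Y_0^4$, the polynomial
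\[
\Psi(z,w)=(z-a_1)(z-a_2)(w-\bar a_3)(w-\bar a_4)-(z-a_3)(z-a_4)(w-\bar a_1)(w-\bar a_2)
\]
vanishes at $(q,\bar q)$. If every $\Psi$ is zero, then $\{a_1,a_2\}=\{a_3,a_4\}$ in every solution, and we are done by summing Lemma~\ref{lem:local} over $Y'=Z=\{a\}$.

Otherwise, note that the irreducible factors of a non-zero $\Psi$ can be scaled to have coefficients of height $O(H)$ \cite[Section 1.6]{BG}. By taking resultants, a common zero of two non-proportional irreducible polynomials of this kind has height $O(H)$. As $h(q)>CH$, a single irreducible $\Phi$ with $\Phi(q,\bar q)=0$ divides every $\Psi$. For the same reason, $\Phi$ is proportional to $\overline{\Phi(\bar w,\bar z)}$. So $\Phi$ has the same degree $d\in\{1,2\}$ in each variable.

We look for $a^*\in\C\setminus\{a\}$ with $\Phi(a,\overline{a^*})=0$. If $d=2$, then $\Phi(a,\cdot)$ has two distinct roots for all but at most six values of $a$. If $d=1$, it has a root for all but at most one value of $a$. This root is $\bar a$ only when $\Phi(a,\bar a)=0$, which confines $a$ to a generalised circle through $q$. In either case $a^*$ exists for at least $|Y|/4$ points $a\in Y_0$.

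If a solution has $a_1=a$, then $\Psi(a,\overline{a^*})=0$ gives $a_3=a$, $a_4=a$ or $a_2=a^*$. Lemma~\ref{lem:local}, applied within $Y_0$, gives $4=\rho_q(\{a\})\le72g_q(\{a,a^*\}\cap Y_0)$. Each point equals $a^*$ for at most two values of $a$. Summing over $a$ yields $|Y|\le216\rho_q(Y_0)$.
\end{proof}

\section{Finding a smaller pair via the product formula}

In this section and the next, $M$ is a large integer and we assume the following.
\begin{itemize}
\item[(H)] The pair $(X,Y)$ is algebraic and $M^{-2}$-separated, $\beta(X,Y)\le M^{-9}$, and all its points have height at most $H$, where $H\ge1$.
\end{itemize}
Then differences of points have height at most $3H$, and $h(\delta(q,a))\le6H$. Put $c_v=20$ for archimedean $v$, and $c_v=1$ otherwise. Define
\[
\lambda_v(x,y)=\log^+|x-y|_v^{-1},\qquad\psi_v(q,a)=\max\big(0,\lambda_v(q,a)-\lambda_{\bar v}(q,a)\big).
\]
Note that $\int\lambda_v(x,y)\,dv\le3H$ for distinct $x,y\in X\cup Y$.

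\begin{lemma}\label{lem:rect}
Let $0<\kappa<1/2$, let $M$ be large in terms of $\kappa$, and assume \textup{(H)}. Then at least one of the following holds.
\begin{enumerate}
\item There is a non-degenerate pair of subsets $X'\subseteq X$, $Y'\subseteq Y$ with $|Y'|\le M^{-1/2}|Y|$ and $\beta(X',Y')\ll\kappa^{-2}\beta(X,Y)$.
\item Whenever $F\in Y^M$ is a random tuple whose entries are each uniformly distributed, and $q\in X$ is uniform and independent of $F$,
\[
\Ex\int\max_j\psi_v(q,F_j)\,dv\ll\kappa MH .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We first define a random \emph{grid of mesh $r$} at $v$. If $v$ is non-archimedean, its cells are the closed balls of radius $r$. If $v$ is archimedean, embed $\K$ in $\C$ via $v$, and take a uniformly random translate of an array of squares with side $0.45r$ and period $0.5r$. In both cases the cells have diameter at most $r$, distinct cells are at distance at least $r/c_v$, and any two given points are both covered with probability at least $1/2$.

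For each $v$ and $t>0$, take two independent grids, of mesh $e^{-t}$ and $c_ve^{-(1-\kappa)t}$. Colour the cells of the second grid red or blue independently at random. Each cell $Q$ of the first grid gives sets
\[
X'=\{q\in X\cap Q:\bar q\text{ is in a red cell}\},\qquad Y'=\{a\in Y\cap Q:\bar a\text{ is in a blue cell}\}.
\]
We call $(X',Y')$ a \emph{rectangle} if both sets are non-empty. Every $q\in X'$ and $a\in Y'$ then satisfy
\begin{equation}\label{eq:tiny}
|\delta(q,a)|_v\le e^{-\kappa t}.
\end{equation}
Let $W(X',Y')$ be the probability that $(X',Y')$ occurs as a rectangle, integrated over $t>0$ and $v$. Put $\nu(X',Y')=W(X',Y')|X'||Y'|/(|X||Y|)$.

Distinct points $x,y$ can lie in the same cell $Q$ only if $t\le\lambda_v(x,y)$. Hence
\begin{equation}\label{eq:overlap}
\sum_{x,y\in X'\cup Y'}W(X',Y')\le3H\quad\text{for each fixed }x\ne y,
\end{equation}
and so $\sum\nu(X',Y')\le3H$.

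Next, let $Z_{q,v,t}=\{a\in Y:|\log|\delta(q,a)|_v|\ge\kappa t/3\}$. Suppose that $(X',Y')$ occurs at $(v,t)$ and $q\in X'$. By \eqref{eq:tiny}, we have $Y'\subseteq Z_{q,v,t}$, and every solution with $a_1\in Y'$ has another entry in $Z_{q,v,t}$. Lemma~\ref{lem:local} gives $\rho_q(Y')\le72g_q(Z_{q,v,t})$. Moreover,
\[
\iint g_q(Z_{q,v,t})\,dt\,dv=\frac6\kappa\sum_{a\in Y}g_q(\{a\})h(\delta(q,a))\le\frac{36H}{\kappa}\rho_q(Y).
\]
For given grids and colours, $q$ belongs to at most one set $X'$. Summing over $q$, and then arguing in the same way with the pins in $Y$, we obtain
\begin{equation}\label{eq:avbeta}
\sum\nu(X',Y')\beta(X',Y')\le C\kappa^{-1}H\beta(X,Y).
\end{equation}
Call a rectangle \emph{small} if $|Y'|\le M^{-1/2}|Y|$.

\textbf{Case 1: the small rectangles have total $\nu$-weight more than $\kappa H$.} By \eqref{eq:avbeta}, those with $\beta(X',Y')\le2C\kappa^{-2}\beta(X,Y)$ have $\nu$-weight at least $\kappa H/2$. By \eqref{eq:size}, these have $|X'|,|Y'|\ge40M$.

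Each degenerate one among them has a generalised circle $\Gamma$ containing more than half of $X'$ and of $Y'$. By separation, $\Gamma$ contains at most $|Y|/M$ points of $Y$. Apply Lemma~\ref{lem:inc} with $r=M$ to the sets $Y'\cap\Gamma$, using \eqref{eq:overlap}. This gives $\sum W(X',Y')|Y'|^2\ll H|Y|^2/M$, where the sum is over these degenerate rectangles. The same bound holds with $X$ in place of $Y$. By Cauchy--Schwarz their $\nu$-weight is $O(H/M)$, which is less than $\kappa H/2$. So (1) holds.

\textbf{Case 2: the small rectangles have total $\nu$-weight at most $\kappa H$.} Fix $q,a$ and $v$, and suppose that
\begin{equation}\label{eq:interval}
\frac{\lambda_{\bar v}(q,a)+\log c_v}{1-\kappa}<t<\lambda_v(q,a)-\log c_v .
\end{equation}
Then $|a-q|_v<e^{-t}/c_v$ and $|\bar a-\bar q|_v>c_ve^{-(1-\kappa)t}$. So, with probability at least $\frac12\cdot\frac12\cdot\frac14$, some rectangle has $q\in X'$ and $a\in Y'$. The set of $t$ satisfying \eqref{eq:interval} has length at least $\psi_v(q,a)-\kappa\lambda_v(q,a)-2\log c_v$. Therefore
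\[
\max_j\psi_v(q,F_j)\le\kappa\sum_j\lambda_v(q,F_j)+2\log c_v+16\int_0^\infty\pi_{v,t}\,dt,
\]
where $\pi_{v,t}$ is the probability, over the grids and colours, that some rectangle has $q\in X'$ and an entry of $F$ in $Y'$. Integrating over $v$ and taking expectations, the quantity in (2) is at most
\[
3\kappa MH+2\log20+16\sum W(X',Y')\frac{|X'|}{|X|}\min\Big(1,\frac{M|Y'|}{|Y|}\Big).
\]
In the last sum, the small rectangles contribute at most $\kappa MH$, and the others at most $M^{1/2}\sum\nu(X',Y')\le3M^{1/2}H$. This proves (2).
\end{proof}

\section{Applying the determinant method}

We now show that the second alternative of Lemma~\ref{lem:rect} forces the angles to have small height. For $\mathbf q\in X^M$ and $F\in Y^M$, consider the L\"owner matrix $L=L(\mathbf q,F)$ with entries
\[
L_{ij}=\frac1{\delta(q_i,F_j)}=\frac{\overline{F_j}-\overline{q_i}}{F_j-q_i}.
\]

\begin{lemma}\label{lem:nonzero}
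Assume \textup{(H)}. If $F$ has distinct entries and $\mathbf q$ is uniform on $X^M$, then $\det L=0$ with probability $O(1/M)$.
\end{lemma}

\begin{proof}
Expose the rows one at a time. Given fewer than $M$ rows, choose a non-zero vector $(b_j)$ which they all annihilate, and put
\[
S_0(z)=\sum_j\frac{b_j}{F_j-z},\qquad S_1(z)=\sum_j\frac{b_j\overline{F_j}}{F_j-z}.
\]
If the row of $q$ lies in their span, then $\bar qS_0(q)=S_1(q)$. The function $S_0$ has fewer than $M$ zeros. The rational function $R=S_1/S_0$ has degree less than $M$, and $R(F_j)=\overline{F_j}$ whenever $b_j\neq0$.

If $\deg R\ne1$, each solution of $\bar z=R(z)$ is a fixed point of $\bar R\circ R$, where $\bar R$ has the conjugate coefficients. There are at most $(M-1)^2+1$ of these. If $\deg R=1$, the solutions lie on a generalised circle which meets $Y$, so at most $M^{-2}|X|$ of them are in $X$. Thus each row is dependent with probability at most $M^{-2}+M^2/|X|$. By \eqref{eq:size} we have $|X|\ge M^{18}$, and the lemma follows.
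\end{proof}

At each place $v$ we have $|L_{ij}|_v\le r_is_j$, where
\[
r_i=c_v\max(1,|\overline{q_i}|_v)\exp\big(\max_j\psi_v(q_i,F_j)\big),\qquad s_j=\max(1,|\overline{F_j}|_v).
\]
Let $B_v$ be $\prod_ir_i\prod_js_j$, multiplied by $4^MM!$ if $v$ is archimedean. Then $B_v\ge1$ and $|\det L|_v\le B_v$. When $\det L\ne0$, put
\[
\gamma_v=M^{-2}\log\big(B_v/|\det L|_v\big)\ge0 .
\]
The product formula gives
\begin{equation}\label{eq:gamma}
\int\gamma_v\,dv=M^{-2}\int\log B_v\,dv .
\end{equation}
The next lemma says that $\gamma_v$ is large whenever $\mathbf q$ and $F$ are distributed differently at $v$.

\begin{lemma}\label{lem:equi}
Suppose that $\det L\ne0$. Let $p\in\K$, $T>0$ and $\theta\ge16/M$. Let $u_v(x)$ be $\log|x-p|_v$ truncated to the interval $[-T,T]$. Then
\[
\Delta:=\frac1M\Big|\sum_ju_v(F_j)-\sum_iu_v(q_i)\Big|\le\theta T+512\,\theta^{-2}\gamma_v .
\]
\end{lemma}

\begin{proof}
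Assume that $\Delta>\theta T$, and put $\ell=\Delta/2$. We treat the case where the first sum is the larger; the other case follows by transposing. Let $x(s)$ count the $i$ with $\log|q_i-p|_v\le s$, and let $y(s)$ count the $j$ with $\log|F_j-p|_v\le s$. Then $\int_{-T}^T(x(s)-y(s))\,ds=M\Delta$, and so
\[
\int_{-T}^T\big(x(s)-y(s+\ell)\big)\,ds\ge M\Delta/2 .
\]
Fix $s$ with $m:=x(s)-y(s+\ell)\ge M\Delta/(4T)$. Then $m\ge M\theta/4\ge4$. Put $J=\lfloor m/4\rfloor\ge m/8$.

Consider the block of $L$ formed by the rows counted by $x(s)$ and the columns not counted by $y(s+\ell)$. On this block, $\xi_{ij}=(q_i-p)/(F_j-p)$ satisfies $|\xi_{ij}|_v\le e^{-\ell}$. Write $L=L'+L''$, where $L''_{ij}=L_{ij}\xi_{ij}^J$ on the block and $L''_{ij}=0$ elsewhere. On the block,
\[
L'_{ij}=(\overline{F_j}-\overline{q_i})\sum_{0\le d<J}\frac{(q_i-p)^d}{(F_j-p)^{d+1}},
\]
which has rank at most $2J$. The block omits $M-x(s)$ rows and $y(s+\ell)$ columns, so $L'$ has rank at most $M-m+2J$.

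Expand $\det(L'+L'')$ by rows into $2^M$ determinants. Each non-zero one takes at least $m-2J\ge m/2$ rows from $L''$. We have $|L''_{ij}|_v\le e^{-\ell J}r_is_j$. Also $|L'_{ij}|_v\le r_is_j$, with an extra factor $2$ if $v$ is archimedean. Hence $|\det L|_v\le B_ve^{-\ell Jm/2}$. This gives $M^2\gamma_v\ge\ell m^2/16\ge M^2\theta^2\Delta/512$.
\end{proof}

\begin{lemma}\label{lem:small}
Let $\epsilon>0$, let $\kappa$ be small in terms of $\epsilon$, and let $M$ be large in terms of both. Assume \textup{(H)} and alternative \textup{(2)} of Lemma~\ref{lem:rect}. Then, for independent uniform $p\in X$ and $a,a'\in Y$,
\[
\Ex\,h\big(\delta(p,a)/\delta(p,a')\big)\le\epsilon H .
\]
\end{lemma}

\begin{proof}
Given $p$, take two independent copies of the construction in Lemma~\ref{lem:tuples} at the pin $p$. They supply $a$ and $a'$, and twelve tuples $F^l$ with uniformly distributed entries. Put $\omega=\delta(p,a)/\delta(p,a')$. There are signs $e_l$ with $\sum_le_l=0$ such that
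\begin{equation}\label{eq:omega}
\omega^2=\prod_{l=1}^{12}\delta(p,F_i^l)^{e_l}\qquad(1\le i\le M).
\end{equation}
Choose $\mathbf q\in X^M$ uniformly and independently. Let $\mathcal E$ be the event that all twelve determinants $\det L(\mathbf q,F^l)$ are non-zero. By Lemmas~\ref{lem:tuples} and~\ref{lem:nonzero}, it fails with probability $O(M^2\beta(X,Y)+1/M)=O(1/M)$.

On $\mathcal E$, let $\Sigma_v$ be the sum of $\gamma_v+\gamma_{\bar v}$ over the twelve matrices. By \eqref{eq:gamma} and alternative (2),
\begin{equation}\label{eq:Sigma}
\Ex\Big(1_{\mathcal E}\int\Sigma_v\,dv\Big)\ll M^{-2}\big(M\log M+MH+\kappa M^2H\big)\ll\kappa H .
\end{equation}

Fix an outcome in $\mathcal E$, a place $v$ and an integer $J\ge1$. Put
\[
U_i=\sum_l\Big(\big|\log|F_i^l-p|_v\big|+\big|\log|F_i^l-p|_{\bar v}\big|\Big),\qquad A_v=\frac1M\sum_iU_i ,
\]
so that $\int A_v\,dv\le144H$. We claim that
\begin{equation}\label{eq:pointwise}
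\big|\log|\omega|_v\big|\le72A_v/J+512\cdot16^J\,\Sigma_v .
\end{equation}
This is clear from \eqref{eq:omega} if $A_v=0$. Otherwise, let $\pi(T)$ be the proportion of indices $i$ with $U_i>T$. We have $\sum_{j=1}^J2^jA_v\pi(2^jA_v)\le2A_v$. So some $T=2^jA_v$ with $1\le j\le J$ satisfies $T\pi(T)\le2A_v/J$, and Markov's inequality gives $\pi(T)\le1/2$.

Define $u_v$ and $u_{\bar v}$ as in Lemma~\ref{lem:equi}, with this $T$, and put
\[
V_i=\sum_le_l\big(u_v(F_i^l)-u_{\bar v}(F_i^l)\big).
\]
If $U_i\le T$ then the truncation has no effect, and \eqref{eq:omega} gives $V_i=2\log|\omega|_v$. For the other indices, $|V_i|\le24T$. Hence
\[
\big|\log|\omega|_v\big|\le\Big|\frac1M\sum_iV_i\Big|+24T\pi(T).
\]
Apply Lemma~\ref{lem:equi} with $\theta=4^{-J}$ to each $F^l$, at both $v$ and $\bar v$. Since $\sum_le_l=0$, the averages over $\mathbf q$ cancel, and we get $|\frac1M\sum_iV_i|\le24\theta T+512\theta^{-2}\Sigma_v$. As $\theta T\le A_v/J$, this proves \eqref{eq:pointwise}.

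Integrate \eqref{eq:pointwise} over $v$ and use \eqref{eq:Sigma}. Outside $\mathcal E$, use the bound $h(\omega)\le12H$. We obtain
\[
\Ex\,h(\omega)\ll\big(1/J+16^J\kappa+1/M\big)H .
\]
Choose $J$ large in terms of $\epsilon$, then $\kappa$ small, and then $M$ large.
\end{proof}

\section{Proof of the main result}

\begin{proof}[Proof of Proposition~\ref{prop:step}]
The value of $\beta$ and the property of non-degeneracy depend only on which points coincide, which equations \eqref{eq:sol} hold, and which quadruples lie on generalised circles. These are polynomial conditions over $\mathbb Q$ on the real coordinates. By the Tarski transfer principle, we may therefore assume that $(X,Y)$ is algebraic.

By \eqref{eq:size}, Lemma~\ref{lem:sep} applies with $\tau=M^{-3}$. If the resulting sets have subsets of density at least $1/2$ forming a flexible pair, pass to those subsets. Then $(*)$ holds, and we apply Lemma~\ref{lem:redraw}. We obtain a $40M^{-3}$-separated algebraic pair $(X_1,Y_1)$ with
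\[
|X_1||Y_1|\le|X||Y|,\qquad\beta(X_1,Y_1)\ll\beta(X,Y),
\]
in which at least half of each set has height $O(G)$. Here $G=G(X_1,Y_1)$, and $G>\eta_0$ by Lemma~\ref{lem:Glow}.

Apply Lemma~\ref{lem:heavy} in both directions. After removing a proportion $O(M^{-10})$ of each set, we have a pair $(X_2,Y_2)$ satisfying (H) with $H=C_1G$, for an absolute constant $C_1$. Put $\epsilon=10^{-4}/C_1$, and fix $\kappa$ as in Lemma~\ref{lem:small}. Thus $\kappa$ is an absolute constant.

Apply Lemma~\ref{lem:rect} to $(X_2,Y_2)$ and to $(Y_2,X_2)$. If alternative (1) holds for either, we are done. Otherwise, by Lemma~\ref{lem:small}, both random variables \eqref{eq:angleheights} for $(X_2,Y_2)$ have mean at most $10^{-4}G$. By Markov's inequality, each of those for $(X_1,Y_1)$ exceeds $G/2$ with probability at most $2\cdot10^{-4}+O(M^{-10})<10^{-3}$. This contradicts the minimality of $G$.
\end{proof}

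\begin{proof}[Proof of Theorem~\ref{thm:main}]
By enlarging $C$, we may assume that $k$ is a large integer. By passing to a subset of $P$, we may assume that the richest generalised circle $\Gamma$ omits exactly $k$ points. Put $n=|P|$ and $N=\max_{q\in P}|\cA_q(P)|$.

If $|P\cap\Gamma|\ge n/6$, let $X=P\setminus\Gamma$, and let $Y$ consist of $\min(k,n-k)$ points of $P\cap\Gamma$. Otherwise, split $P$ into two nearly equal parts $X$ and $Y$. In both cases $(X,Y)$ is non-degenerate and $k/6\le|X|,|Y|\le k$. By \eqref{eq:rhoN},
\[
\beta(X,Y)\ll(N/k^2)^{1/4}.
\]

Let $s=\sqrt{\log k}$, $M=\lceil e^s\rceil$ and $J=\lfloor4s\rfloor+1$. If $\beta(X,Y)\le M^{-10}C_0^{-J}$, then Proposition~\ref{prop:step} can be applied $J$ times in succession. This produces a pair with $|X'||Y'|\le M^{-J/2}k^2<1$, which is impossible. Hence $\beta(X,Y)>M^{-10}C_0^{-J}\ge e^{-O(s)}$, and so $N\ge k^2e^{-O(s)}$.
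\end{proof}

\section{The case of rich lines or circles}\label{sec:rich}

For Theorem~\ref{thm:all} we use the reduction to convexity from \cite{KPR,BRW}, together with the following result of Stevens and Warren \cite[Corollary 2]{SW}.

\begin{theorem}\label{thm:SW}
If $A\subset\R$ is finite with $|A|\ge2$, and $f$ is strictly convex or concave, then
\[
|A-A|^5|f(A)-f(A)|^5\gg|A|^{13}(\log|A|)^{-C}.
\]
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
By Theorem~\ref{thm:main}, we may assume that some generalised circle $\Gamma$ contains at least $n/2$ points of $P$. We choose two pins $p,q\in P$, and write $x=\arg(u-p)$ and $y=\arg(u-q)$ as $u$ moves along $\Gamma$.

If $\Gamma$ is a line, take it to be $\R$. Since $P$ is not exceptional, we can choose $p,q\notin\Gamma$ with $q\notin\{p,\bar p\}$. If $\Gamma$ is a circle, take it to be the unit circle, and choose $p\in\Gamma$ and $q\notin\Gamma\cup\{0\}$. In the two cases we have, respectively,
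\[
\frac{dy}{dx}=\frac{\operatorname{Im}q}{\operatorname{Im}p}\cdot\frac{|u-p|^2}{|u-q|^2}
\qquad\text{and}\qquad
\frac{dy}{dx}=1+\frac{1-|q|^2}{|u-q|^2}.
\]
Each expression is non-constant and has $O(1)$ zeros and critical points. So $\Gamma$ splits into $O(1)$ arcs, on each of which $y=f(x)$ is strictly monotone and strictly convex or concave, and on which $x$ and $y$ vary by less than $\pi$. One arc contains $\gg n$ points of $P$. Let $A$ be the set of their $x$-values. Then $|\cA_p(P)|\gg|A-A|$ and $|\cA_q(P)|\gg|f(A)-f(A)|$, and Theorem~\ref{thm:SW} completes the proof.
\end{proof}

Any improvement of the exponent $13/10$ for $\max(|A-A|,|f(A)-f(A)|)$ carries over to Theorem~\ref{thm:all}. When only boundedly many points lie off $\Gamma$, the question is a sum-product problem, and our induction does not apply because it needs many pins. We have neither proved nor disproved the exponent $2-o(1)$ in that case. For the similar problem concerning $AA$ and $(A+1)(A+1)$, that exponent is false, as Roche-Newton, Schildkraut and Warren \cite{RSW} showed using the construction of \cite{BSSZ}.

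\end{document}
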